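\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\eps}{\epsilon}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{counterexample}[theorem]{A counterexample}

\begin{document}

\title[The Density of Stable Minimal Hypercones]{A Universal Density Bound\\ for Stable Minimal Hypercones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every embedded stable minimal hypercone in $\RR^{n+1}$ has density at most
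$180\,n^{3/2}$. The link of the cone may be singular. A bound depending only on the dimension
was previously known for $n\le 7$. It follows that, in every dimension, the stable hypercones
form a compact family. We show that the same constant bounds the density of a stable minimal
hypersurface at each of its singular points. It also bounds all the area ratios of a connected,
properly embedded, stable minimal hypersurface in $\RR^{n+1}$, provided those ratios are bounded
at all. The main step is an area inequality for embedded minimal hypersurfaces in the sphere,
obtained from a differential inequality for the inscribed radius.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $|M|$ for the area of a submanifold $M$ and $A$ for its second fundamental form.
The open ball of radius $r$ about $x$ is $\BB(x,r)$, or $\BB_r$ if $x=0$, and $\Sph^n$ is the unit
sphere in $\RR^{n+1}$. We assume throughout that $n\ge 3$.

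A {\em minimal hypersurface} in a smooth Riemannian $(n+1)$-manifold will mean a smooth, embedded,
two-sided $n$-dimensional submanifold $M$ of locally finite area that is stationary as a
multiplicity one varifold and whose singular set
\[
  \sing M=\overline M\setminus M
\]
satisfies $\HH^{n-2}(\sing M)=0$. Points near which $\overline M$ is smooth are always counted as
points of $M$. We call $M$ {\em stable} if the second variation of area is nonnegative for
variations with compact support in $M$. (For stable $M$, one gets the same class by assuming only
that $\HH^{n-1}(\sing M)=0$; see~\cite{Wic}.)
A {\em minimal cone} is a minimal hypersurface $C\subset\RR^{n+1}$ that is invariant under dilations.
Its {\em link} is $\Sigma=C\cap\Sph^n$, and its {\em density} is
\[
  \Theta(C)=\frac{|\Sigma|}{|\Sph^{n-1}|}.
\]

Stable cones are the models for the singularities of stable hypersurfaces and of min-max
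hypersurfaces. If $C$ minimizes area, then comparison with the unit sphere shows that
$|C\cap\BB_1|\le\frac12|\Sph^n|$, so the minimizing cones of a given dimension form a compact family.
Stability allows no such comparison, and the compactness theorem of Schoen and Simon~\cite{SS}
takes an area bound as a hypothesis. Can the areas of a sequence of stable cones blow up?

For $n\le 6$, every stable cone is a hyperplane~\cite{Simons,SS}. For $n=7$, Edelen~\cite{Ede}
proved compactness for stable cones of bounded density. Dipierro, Serra, Tsiamis, and
Valdinoci~\cite[Theorem~4.4]{DSTV} recently removed the density hypothesis in that dimension.
There the links are six-dimensional, and the stable Bernstein theorem in $\RR^7$~\cite{HLW} gives
pointwise curvature estimates for them. For $n\ge 8$ the links can be singular, so there are no such
estimates, and to my knowledge the question has been open in each of those dimensions.
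We answer it in all dimensions:

\begin{theorem}[Density Theorem, \S\ref{density-theorem}]\label{intro-density}
If $C\subset\RR^{n+1}$ is a stable minimal cone, then
\[
   \Theta(C)\le 180\,n^{3/2}.
\]
\end{theorem}

The proof does not use the stable Bernstein theorem. Embeddedness is essential: for each $n\ge7$
there are immersed stable cones of arbitrarily large density (\S\ref{counterexample}).
I do not know the best exponent; for minimizing cones, the comparison above gives the exponent $1/2$.

\begin{theorem}[Compactness Theorem, \S\ref{compactness-theorem}]\label{intro-compactness}
Every sequence of stable minimal cones in $\RR^{n+1}$ has a subsequence that converges, with
multiplicity one, to a stable minimal cone.
\end{theorem}

The bound extends from cones to other stable hypersurfaces, both at singular points and at infinity.
Let $\omega_n$ be the volume of the unit ball in $\RR^n$.

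\begin{theorem}[\S\ref{point-theorem}]\label{intro-point}
A stable minimal hypersurface in a smooth Riemannian $(n+1)$-manifold has density at most
$180\,n^{3/2}$ at every point.
\end{theorem}

\begin{theorem}[\S\ref{complete-theorem}]\label{intro-complete}
Let $M\subset\RR^{n+1}$ be a smooth, connected, properly embedded, stable minimal hypersurface.
If $\sup_R R^{-n}|M\cap\BB_R|<\infty$, then
\[
  |M\cap\BB(x,R)|\le 180\,n^{3/2}\,\omega_nR^n\qquad\text{for all $x$ and $R$}.
\]
\end{theorem}

By~\cite{Flo}, the growth hypothesis may equally well be stated for intrinsic balls.
We make no claim that it holds automatically.

The Density Theorem comes from an inequality that does not involve stability:

\begin{theorem}[Area Inequality, \S\ref{area-theorem}]\label{intro-area}
If $\Sigma$ is the link of a minimal cone in $\RR^{n+1}$ and $K\ge\sqrt n$, then
\[
  |\Sigma|\le 41K\,|\Sph^n|+\frac1{K^2}\int_\Sigma\Big(|A|^2+\frac{12}{n-2}\,\big|\nabla|A|\big|^2\Big).
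\]
\end{theorem}

It also implies that the area of a closed embedded minimal hypersurface in $\Sph^n$ is bounded
linearly by the absolute value of its first Jacobi eigenvalue (Corollary~\ref{eigenvalue-corollary}).

The proof resembles White's method for controlling area blow-up~\cite[Theorem~2.6]{White}.
White starts with a region in which area is known to be bounded and a function that is strictly
subharmonic where area is not known to be bounded. Integrating the divergence of a truncated gradient
of that function carries the bound from the first region to the second.
Here the areas might blow up at every point of the sphere, so no fixed ambient function will do.
We use instead $\log k$, where $1/k(x)$ is the radius of the largest ball that touches the
hypersurface at $x$ from a given side and contains none of its points. Where $k$ and $|A|$ are bounded,
so is the area, because normal segments are disjoint. Where $k$ is much larger than $|A|$, we show that
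$\log k$ is a strict subsolution, on the link, of an equation in divergence form.
We have no control over the sheet that the ball touches on its far side, and all that we use about that
sheet is the maximum principle of~\cite{White}.

The function $k$ and the two-point calculation behind it are due to Andrews~\cite{And} and
Brendle~\cite{Bre1,Bre2}. Brendle's inequality for $\Delta\log k$ has an error term $-|A|^2$ that is too
large for our purpose. The new point is that the error disappears if the Laplacian is changed slightly
(Remark~\ref{brendle-remark}). If one assumes a pointwise bound on $|A|$, then an area bound already
follows from Howard's rolling theorem~\cite{How}.

Sections~\ref{inscribed-section}--\ref{density-section}, with the cutoff lemma in the appendix, contain
the whole proof of the Density Theorem. Sections~\ref{tangent-section} and~\ref{complete-section}
deduce Theorems~\ref{intro-compactness}--\ref{intro-complete} by showing that the relevant limit cones
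have multiplicity one.

\section{The Inscribed Radius}\label{inscribed-section}

\begin{definition}[{\cite[Definition~2.1]{White}}]
A closed set $Z\subset\RR^{n+1}$ is an {\em $(n,0)$ set} if, whenever $f$ is a ${\rm C}^2$ function and
$f|Z$ has a local maximum at $y$, the sum of the $n$ smallest eigenvalues of $D^2f(y)$ is at most $0$.
\end{definition}

The support of a stationary $n$-varifold is an $(n,0)$ set~\cite[Corollary~2.8]{White}.
We use the definition through the barrier principle~\cite[Theorem~7.1]{White}, in the following form:
\begin{equation}\label{barrier}
\begin{gathered}
\text{if $f|Z$ has a local minimum at $y$ and $Df(y)\ne0$,}\\
\text{then the trace of $D^2f(y)$ on $Df(y)^\perp$ is nonnegative.}
\end{gathered}
\end{equation}
(To see this directly, take $f(y)=0$, apply the definition to $-f+\beta f^2$, and let $\beta\to\infty$.)

In this section, $Z$ is an $(n,0)$ set, and $M$ is a relatively open subset of $Z$ that is a smooth
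hypersurface with zero mean curvature and with unit normal $\nu$. Our sign convention is $A=-D\nu$.
For $x\in M$, let
\begin{equation}\label{k-def}
  k(x)=\sup_{y\in Z\setminus\{x\}}\frac{2\,(y-x)\cdot\nu(x)}{|y-x|^2},
\end{equation}
and let
\[
  U=\{x\in M: k(x)>10\,|A(x)|\}.
\]

\begin{lemma}\label{semiconvex-lemma}
The function $k$ is finite, nonnegative, and continuous on $M$. On the open set $U$, the supremum
in~\eqref{k-def} is attained, and $\log k$ is locally Lipschitz and locally semiconvex.
\end{lemma}

\begin{proof}
Fix $x_0\in M$, and let $\lambda\ge0$ be the largest principal curvature at $x_0$.
Letting $y\to x_0$ in the corresponding direction shows that $k(x_0)\ge\lambda$.
As $x$ and $y$ both tend to $x_0$, the quotient in~\eqref{k-def} has upper limit $\lambda$.
The quotient is also at most $2/|y-x|$, and it is continuous for $y\ne x$.
These facts imply that $k$ is finite and continuous at $x_0$.

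If $x_0\in U$, then $k(x_0)>\lambda$. Hence for $x$ near $x_0$, the supremum can be taken over a fixed
compact subset of $Z\setminus\{x_0\}$. Thus near $x_0$, the positive function $k$ is the maximum of a
compact family of smooth functions with uniform ${\rm C}^2$ bounds.
\end{proof}

\begin{theorem}\label{subsolution-theorem}
On $U$, let $w=\log k$ and $P=I+2k^{-1}A$. Then, in the sense of distributions,
\begin{equation}\label{subsolution}
  \Div_M(P\nabla w)\ge\frac23|\nabla w|^2-\frac{|\nabla|A||^2}{9k^2}.
\end{equation}
\end{theorem}

\begin{proof}
The tensor $P$ is locally Lipschitz, and its eigenvalues lie in $[\frac45,\frac65]$.
By Lemma~\ref{semiconvex-lemma}, the Hessian of $w$ is a measure whose singular part is nonnegative.
Thus it suffices to prove~\eqref{subsolution} pointwise almost everywhere.

Let $x_0\in U$ be a point at which $|A|$ is differentiable and $w$ has a second order Taylor expansion.
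Almost every point has these properties, by the theorems of Rademacher and Alexandrov.
Choose normal coordinates on $M$ at $x_0$ whose coordinate vectors $e_1,\dots,e_n$ are principal
directions, with principal curvatures $\lambda_i$. Subscripts on $w$, and on the function $Q$ below,
denote derivatives in these coordinates. Put $a_i=\lambda_i/k$, so that
\[
  \sum_i a_i=0,\qquad \sum_i a_i^2\le\frac1{100}.
\]
Since $\Div A=0$ by the Codazzi equations, the left side of~\eqref{subsolution} at $x_0$ is
\begin{equation}\label{pointwise-div}
  \sum_i(1+2a_i)\,w_{ii}-2\sum_ia_iw_i^2.
\end{equation}

Let $y_0$ attain the supremum in~\eqref{k-def} at $x_0$. There are smooth functions that touch $w$ from
above at $x_0$ and whose Hessians there are arbitrarily close to that of $w$. It suffices to
estimate~\eqref{pointwise-div} for such a function. We denote it again by $w$, and we write $k=e^w$. Then
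\[
  Q(x,y)=\tfrac12k(x)|y-x|^2-(y-x)\cdot\nu(x)
\]
is smooth, $Q(x,y)\ge0$ for $x\in M$ near $x_0$ and $y\in Z$, and $Q(x_0,y_0)=0$.

We compute the derivatives of $Q$ at $(x_0,y_0)$. Let
\[
  z=y_0-x_0,\qquad z_i=z\cdot e_i,\qquad h=z\cdot\nu=\tfrac12k|z|^2>0.
\]
Since $Q(\cdot,y_0)$ has a local minimum at $x_0$,
\[
  0=Q_i=hw_i-k(1-a_i)z_i.
\]
Hence
\begin{equation}\label{first-order}
  z_i=\frac hk\,v_i,\qquad\text{where}\quad v_i=\frac{w_i}{1-a_i}.
\end{equation}
Let $v=\sum v_ie_i$. From $2h/k=|z|^2=h^2+\sum z_i^2$, we get
\begin{equation}\label{k-over-h}
  \frac kh=\frac{k^2+|v|^2}2.
\end{equation}
Differentiating twice in $x$ and using the Codazzi equations gives
\[
  Q_{ii}=h(w_{ii}+w_i^2)-2kw_iz_i+k-\lambda_i-h\lambda_i(k-\lambda_i)+\sum_lz_l(\nabla_lA)_{ii}.
\]
By~\eqref{first-order}, this is
\begin{equation}\label{Qxx}
  Q_{ii}=h\Big(w_{ii}-\frac{1+a_i}{1-a_i}w_i^2-k^2a_i(1-a_i)+\frac1k(\nabla_vA)_{ii}\Big)+k(1-a_i).
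\end{equation}
Let $R$ be the reflection of $\RR^{n+1}$ across $z^\perp$. Using~\eqref{first-order} again, we find that
\begin{equation}\label{Qy}
\begin{gathered}
  D_yQ=kz-\nu=-R\nu,\qquad D_y^2Q=kI,\\
  D_yQ_i=kw_i\,z-k(1-a_i)e_i=-k(1-a_i)Re_i.
\end{gathered}
\end{equation}

Now let $t_i=\sqrt{1+2a_i}$. For $y\in\RR^{n+1}$ near $y_0$, let $x(y)$ be the point of $M$ whose
$i$th coordinate is $t_i\,(y-y_0)\cdot Re_i$, and let $f(y)=Q(x(y),y)$.
Then $f|Z$ has a local minimum at $y_0$, and $Df(y_0)=-R\nu$. The vectors $Re_i$ are an orthonormal basis
of $Df(y_0)^\perp$. By~\eqref{barrier} and~\eqref{Qy},
\begin{equation}\label{traced}
  \sum_i\big(t_i^2Q_{ii}-2t_ik(1-a_i)+k\big)\ge0.
\end{equation}
Because the mean curvature vanishes,
\begin{gather*}
  \sum_i\big(t_i^2(1-a_i)-2t_i(1-a_i)+1\big)=\sum_i(1-a_i)(t_i-1)^2=:E,\\
  \sum_it_i^2a_i(1-a_i)=\sum_ia_i^2(1-2a_i),\qquad
  \sum_it_i^2(\nabla_vA)_{ii}=\frac1k\,v\cdot\nabla|A|^2.
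\end{gather*}
Substitute~\eqref{Qxx} into~\eqref{traced}, divide by $h$, and use these identities and~\eqref{k-over-h}.
The result is that~\eqref{pointwise-div} is at least
\begin{equation}\label{four-terms}
  \sum_i\frac{1+a_i+4a_i^2}{1-a_i}\,w_i^2
  +k^2\Big(\sum_ia_i^2(1-2a_i)-\frac E2\Big)-\frac E2|v|^2-\frac{v\cdot\nabla|A|^2}{k^2}.
\end{equation}

Since $|a_i|\le\frac1{10}$ and $t_i-1=2a_i/(1+t_i)$, we have
\[
  E\le\frac54\sum_ia_i^2\le\frac1{80},\qquad |v|\le\frac{10}9|\nabla w|.
\]
Thus the first term in~\eqref{four-terms} is at least $\frac9{11}|\nabla w|^2$. The second is nonnegative,
because $\frac45>\frac58$. The third is at least $-\frac1{100}|\nabla w|^2$. The fourth has absolute value
at most
\[
  \frac2{9k}\,|\nabla w|\,|\nabla|A||\le\frac19|\nabla w|^2+\frac{|\nabla|A||^2}{9k^2}.
\]
Since $\frac9{11}-\frac1{100}-\frac19>\frac23$, this proves~\eqref{subsolution}.
\end{proof}

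\begin{remark}\label{brendle-remark}
Taking $t_i=1$ in the proof gives Brendle's inequality~\cite{Bre1,Bre2}
\[
  \Delta w\ge\sum_i\frac{1+a_i}{1-a_i}\,w_i^2-|A|^2.
\]
Passing from a cone to its link adds about $n$ to the right side. Stability, however, only bounds the
average of $|A|^2$ over the link by $(n-2)^2/4$. That is why the term $-|A|^2$ has to be removed.
To first order in $A/k$, the tensor $P$ is the inverse metric of the parallel hypersurface through the
center of the inscribed ball. Thus we are, in effect, measuring the gap between two sheets from halfway
between them.
\end{remark}

\section{The Area Inequality}\label{area-section}

\begin{theorem}[Area Inequality]\label{area-theorem}
Let $\Sigma$ be the link of a minimal cone $C\subset\RR^{n+1}$, and let $K\ge\sqrt n$. Then
\[
  |\Sigma|\le 41K\,|\Sph^n|+\frac1{K^2}\int_\Sigma\Big(|A|^2+\frac{12}{n-2}\,|\nabla|A||^2\Big).
\]
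\end{theorem}

\begin{proof}
Apply Section~\ref{inscribed-section} with $M=C$ and $Z=\overline C$. Both $k$ and $A$ are homogeneous of
degree $-1$, and $A$ vanishes in the radial direction. Hence the radial part of $P\nabla w$ is $-x/|x|^2$,
whose divergence on $C$ is $-(n-2)/|x|^2$. Along $\Sigma$, the radial derivatives contribute
$\frac23-\frac19k^{-2}|A|^2>0$ to the right side of~\eqref{subsolution}. Therefore
\begin{equation}\label{link-inequality}
  \Div_\Sigma(P\nabla w)\ge n-2+\frac23|\nabla w|^2-\frac{|\nabla|A||^2}{9k^2}
\end{equation}
in the sense of distributions on $U\cap\Sigma$. Here and in the rest of the proof, $\nabla$ is the
gradient on $\Sigma$.

Let
\[
  \eta=\Big(1-\frac{10(K+|A|)}k\Big)^+,
\]
with $\eta=0$ where $k=0$. By Lemma~\ref{semiconvex-lemma}, $\eta$ is locally Lipschitz on $\Sigma$, and
its support in $\Sigma$ lies in $U$. Where $\eta>0$, we have $10/k\le1/K$ and
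\[
  \nabla\eta=(1-\eta)\nabla w-\frac{10}k\nabla|A|.
\]
Put $G=|\nabla|A||/K$. Since $0\le P\le\frac65I$, it follows that
\[
  -2\eta\,\nabla\eta\cdot P\nabla w\le\frac{12}5\,\eta\,G\,|\nabla w|
  \le\frac12\eta^2|\nabla w|^2+\frac{72}{25}G^2.
\]
If $\psi:\Sigma\to[0,1]$ is Lipschitz with compact support, then likewise
\[
  -2\eta^2\psi\,\nabla\psi\cdot P\nabla w\le\frac16\eta^2\psi^2|\nabla w|^2+9|\nabla\psi|^2.
\]
Test~\eqref{link-inequality} with $\eta^2\psi^2$. The terms involving $|\nabla w|^2$ cancel, and we obtain
\[
  (n-2)\int_\Sigma\eta^2\psi^2\le\Big(\frac{72}{25}+\frac1{900}\Big)\int_\Sigma G^2+9\int_\Sigma|\nabla\psi|^2.
\]
The singular set of $\Sigma$ has $\HH^{n-3}$ measure zero. So we may let $\psi$ run through the cutoff
functions of Lemma~\ref{cutoff-lemma}, with $p=2$, to get
\begin{equation}\label{thin-bound}
  (n-2)\int_\Sigma\eta^2\le\frac3{K^2}\int_\Sigma|\nabla|A||^2.
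\end{equation}

Let $T=\{x\in\Sigma:\eta<\frac12,\ |A|\le K\}$. By~\eqref{thin-bound} and Chebyshev's inequality,
\[
  |\Sigma\setminus T|\le\frac1{K^2}\int_\Sigma\Big(|A|^2+\frac{12}{n-2}|\nabla|A||^2\Big).
\]
It remains to bound $|T|$. On $T$, we have $k<20(K+|A|)\le40K$. Let $\delta=1/(40K)$, and consider the map
$\Phi(x,t)=x+t\nu(x)$ on the set
\[
  \{(x,t)\in C\times\RR:\ 0<|x|<1,\ \ x/|x|\in T,\ \ 0<t<\delta|x|\}.
\]
This set has measure $\delta|T|/(n+1)$, and $tk(x)<1$ on it. If $y\in\overline C\setminus\{x\}$, then
by~\eqref{k-def},
\[
  |\Phi(x,t)-y|^2\ge t^2+(1-tk(x))\,|y-x|^2>t^2.
\]
Thus $x$ is the unique point of $\overline C$ nearest to $\Phi(x,t)$, and so $\Phi$ is injective.
Since $\sum\lambda_i=0$ and $t|A|\le\frac1{40}$, the inequality $\log(1-s)\ge-s-s^2$ (for $|s|\le\frac12$)
shows that the Jacobian of $\Phi$ satisfies
\[
  \prod_i(1-t\lambda_i)\ge e^{-t^2|A|^2}\ge e^{-1/1600}.
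\]
Finally, $x\cdot\nu(x)=0$, so the image of $\Phi$ lies in the ball of radius $\sqrt{1+\delta^2}$.
Comparing volumes and using $K^2\ge n$ gives
\[
  |T|\le 40K\,e^{1/1600}(1+\delta^2)^{(n+1)/2}\,|\Sph^n|\le41K\,|\Sph^n|. \qedhere
\]
\end{proof}

\section{The Density Theorem}\label{density-section}

Stability bounds the integral in the Area Inequality by a multiple of the area itself. That is the content
of the next lemma, which is the estimate of Schoen, Simon, and Yau~\cite{SSY} with explicit constants.

\begin{lemma}\label{ssy-lemma}
Let $\Sigma$ be the link of a minimal cone in $\RR^{n+1}$, and suppose that its singular set is empty or has
Hausdorff dimension at most $n-8$. Suppose that
\begin{equation}\label{link-stability}
  \int_\Sigma|A|^2\phi^2\le\int_\Sigma\big(|\nabla\phi|^2+\Lambda\phi^2\big)
\end{equation}
for some $\Lambda\ge0$ and all Lipschitz functions $\phi$ with compact support in $\Sigma$. Then
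\[
  \int_\Sigma|A|^2\le\Lambda|\Sigma|,\qquad
  \int_\Sigma|\nabla|A||^2\le\frac{n-1}2\,\Lambda^2\,|\Sigma|.
\]
\end{lemma}

\begin{proof}
Let $\psi_j$ be the cutoff functions of Lemma~\ref{cutoff-lemma} with $p=4$. (If $\Sigma$ is closed, let
$\psi_j=1$.) Taking $\phi=\psi_j$ gives the first assertion.

Simons' identity~\cite{Simons} and the refined Kato inequality of~\cite{SSY} imply that
\[
  \tfrac12\Delta|A|^2\ge\Big(1+\frac2{n-1}\Big)|\nabla|A||^2-|A|^4.
\]
Multiply by $\psi^2$, where $\psi$ has compact support, integrate by parts, and add~\eqref{link-stability}
with $\phi=|A|\psi$. The terms involving $|A|^4$ cancel, as do the cross terms, leaving
\begin{equation}\label{ssy}
  \frac2{n-1}\int_\Sigma|\nabla|A||^2\psi^2\le\int_\Sigma|A|^2\big(\Lambda\psi^2+|\nabla\psi|^2\big).
\end{equation}
Using~\eqref{link-stability} with $\phi=|A|\psi$ once more, we get
$\int|A|^4\psi^2\le c\int|A|^2(\psi^2+|\nabla\psi|^2)$, where $c=c(n,\Lambda)$.
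Put $\psi=\psi_j^2$ and apply the Cauchy--Schwarz inequality:
\[
  \int_\Sigma|A|^4\psi_j^4\le c'\int_\Sigma\big(\psi_j^4+|\nabla\psi_j|^4\big).
\]
Hence $|A|\in L^4(\Sigma)$, and so $\int|A|^2|\nabla\psi_j|^2\to0$. The second assertion now follows from
the first and from~\eqref{ssy} with $\psi=\psi_j$.
\end{proof}

\begin{theorem}[Density Theorem]\label{density-theorem}
If $C\subset\RR^{n+1}$ is a stable minimal cone, then $\Theta(C)\le180\,n^{3/2}$.
\end{theorem}

\begin{proof}
By~\cite{SS}, the singular set of a stable minimal hypersurface is empty if $n\le6$ and has dimension at
most $n-7$ otherwise. If $n\le 6$, then $C$ is therefore a hyperplane. So suppose that $n\ge7$.

Separating variables in the stability inequality shows, as in~\cite{Simons}, that the link $\Sigma$
satisfies~\eqref{link-stability} with $\Lambda=(n-2)^2/4$. By Lemma~\ref{ssy-lemma},
\[
  \int_\Sigma\Big(|A|^2+\frac{12}{n-2}|\nabla|A||^2\Big)
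  \le\Big(\frac{(n-2)^2}4+\frac38(n-1)(n-2)^3\Big)|\Sigma|\le\frac38n^4|\Sigma|.
\]
The Area Inequality with $K=n^2$ now gives $|\Sigma|\le41n^2|\Sph^n|+\frac38|\Sigma|$. Since $|\Sigma|$ is
finite, $|\Sigma|\le66n^2|\Sph^n|$. The theorem follows because
\[
  \frac{|\Sph^n|}{|\Sph^{n-1}|}=\int_{-\pi/2}^{\pi/2}\cos^{n-1}s\,ds
  \le\sqrt{\frac{2\pi}{n-1}}\le\frac{2.71}{\sqrt n}. \qedhere
\]
\end{proof}

\begin{corollary}\label{eigenvalue-corollary}
Let $\Sigma$ be a smooth, closed, embedded minimal hypersurface in $\Sph^n$, and let $\mu$ be the lowest
eigenvalue of its Jacobi operator $-\Delta-|A|^2-(n-1)$. Then $|\Sigma|\le400\,|\mu|\,|\Sph^n|$.
\end{corollary}

\begin{proof}
Inequality~\eqref{link-stability} holds with $\Lambda=|\mu|\ge n-1$. By Lemma~\ref{ssy-lemma}, the integral
in the Area Inequality is at most $13\Lambda^2|\Sigma|$. Take $K=6\Lambda$.
\end{proof}

\begin{counterexample}\label{counterexample}
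There is no density bound for immersed stable cones when $n\ge7$. The minimal Clifford hypersurface
$\Sph^1\times\Sph^{n-2}$ in $\Sph^n$ has $|A|^2=n-1<(n-2)^2/4$, so the cones over all of its covers are stable.

Multiple covers are not the only examples. Otsuki's immersed, rotationally invariant minimal
hypersurfaces~\cite{Ots} are generated by a one-parameter family of curves that tend to the circle
generating the Clifford hypersurface. The angle swept out in one period is a nonconstant analytic function
of the parameter, and it tends to $\sqrt2\,\pi$. Hence there are closed curves in the family that tend to
the circle, and their winding numbers tend to infinity because $\sqrt2$ is irrational. The corresponding
hypersurfaces have unbounded area, and $|A|^2\to n-1$ uniformly. The cones over them are therefore
eventually stable.
\end{counterexample}

\section{Compactness and Tangent Cones}\label{tangent-section}

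For $n\le6$, Theorems~\ref{intro-compactness}--\ref{intro-complete} follow from~\cite{SS}: stable
hypersurfaces have no singular points, and the cones and complete hypersurfaces in question are
hyperplanes. From now on, we assume that $n\ge7$. The Jacobi field arguments in this section follow
Simon~\cite{Sim} and Ilmanen~\cite{Ilm}, and no novelty is claimed for the method.

We use two known theorems.
\begin{enumerate}[\upshape(a)]
\item (Ilmanen~\cite{Ilm}.) If the supports of two stationary integral $n$-varifolds in $\RR^{n+1}$ meet in
a set of $\HH^{n-2}$ measure zero, then they are disjoint.
\item (Schoen and Simon~\cite{SS}.) Let $M_j$ be stable minimal hypersurfaces in balls exhausting
$\RR^{n+1}$, for metrics converging smoothly to the Euclidean metric, and suppose that their areas are
locally uniformly bounded. Then a subsequence converges as varifolds to a stable minimal hypersurface $M$
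with locally constant integer multiplicity. The convergence is smooth, with that multiplicity, on compact
subsets of $\RR^{n+1}\setminus\sing M$.
\end{enumerate}

Each component of a minimal cone is stationary by Lemma~\ref{cutoff-lemma}, and its closure contains the
origin. So by (a), every minimal cone is connected, and so is its link. Thus if the limit in (b) is a cone
$C$, it has a constant multiplicity $q$. We then write $M_j\to qC$.

In that case, over any connected open set with compact closure in $C$, the nearby part of $M_j$ consists,
for large $j$, of $q$ normal graphs, which we call {\em sheets}. By embeddedness, the functions defining the
sheets are strictly ordered. If $q\ge2$, take the difference of two consecutive ones and normalize it to
equal $1$ at a fixed point. By the Harnack inequality and elliptic estimates, a subsequence converges
locally smoothly to a positive solution of the Jacobi equation $\Delta u+|A|^2u=0$ on all of $C$.

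\begin{lemma}\label{jacobi-lemma}
Let $u$ be a positive solution of the Jacobi equation on a minimal cone $C$, and let $W$ be a nonempty,
open, dilation-invariant subset of $C$. Then $u(x)$ does not tend to infinity as $|x|\to\infty$ in $W$.
\end{lemma}

\begin{proof}
The function $u_L=\min\{u,L\}$ is bounded and weakly superharmonic on $C$. Let $\psi_j$ be as in
Lemma~\ref{cutoff-lemma} with $p=2$, and let $\zeta\ge0$ be a compactly supported Lipschitz function on
$\RR^{n+1}$. Testing with $(L-u_L)\psi_j^2\zeta^2$ shows that $|\nabla u_L|^2$ is integrable on bounded sets.
Testing with $\psi_j\zeta$ then shows that $\int_C\nabla u_L\cdot\nabla\zeta\ge0$.
For $\zeta=(\rho^2-|x|^2)^+$, this says that $\int_{C\cap\BB_\rho}x\cdot\nabla u_L\le0$. Hence
$\int_{C\cap\BB_1}u_L(\rho x)$ is a nonincreasing function of $\rho$. If the lemma were false, letting
$\rho\to\infty$ would give
\[
  \frac1L\int_{C\cap\BB_1}u_L\ge|W\cap\BB_1|>0.
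\]
But the left side tends to $0$ as $L\to\infty$, by dominated convergence.
\end{proof}

\begin{theorem}[Compactness Theorem]\label{compactness-theorem}
Every sequence of stable minimal cones $C_j\subset\RR^{n+1}$ has a subsequence that converges as varifolds,
with multiplicity one, to a stable minimal cone $C$. The convergence is smooth away from $\sing C$.
\end{theorem}

\begin{proof}
By the Density Theorem and (b), we may assume that $C_j\to qC$. If $q\ge2$, then the sheets yield a positive
Jacobi field on $C$ that is homogeneous of degree one, contrary to Lemma~\ref{jacobi-lemma}.
\end{proof}

\begin{definition}
A point $x\ne0$ of a hypersurface $M\subset\RR^{n+1}$ is {\em $\eps$-regular} if $\BB(x,\eps|x|)$ is
disjoint from $\sing M$ and if $|A|\le1/(\eps|x|)$ on $M\cap\BB(x,\eps|x|)$.
\end{definition}

By the Compactness Theorem, there is an $\eps\in(0,\frac14)$ such that every stable cone in $\RR^{n+1}$ has
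a ray of $2\eps$-regular points. We fix such an $\eps$. If $M_j\to qC$, then:
\begin{enumerate}[\upshape(i)]
\item\label{limit-regular} If $x_j\in M_j$ is $\eps$-regular and $x_j\to x\ne0$, then $x\in C$.
\item\label{nearby-regular} If $x\in C$ is $2\eps$-regular, then for large $j$, every point of
$M_j\cap\BB(x,\eps|x|/4)$ is $\eps$-regular.
\end{enumerate}
For~\eqref{limit-regular}, the curvature and area bounds show that $\overline C$ is, near $x$, a finite union
of minimal graphs that do not cross. By the strong maximum principle, those that pass through $x$ coincide.
Assertion~\eqref{nearby-regular} follows from the smooth convergence.

\begin{theorem}\label{point-theorem}
Let $M$ be a stable minimal hypersurface in a smooth Riemannian $(n+1)$-manifold, and let $p\in\overline M$.
Then every tangent cone at $p$ has multiplicity one. Hence the density of $M$ at $p$ is at most
$180\,n^{3/2}$.
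\end{theorem}

\begin{proof}
We work in normal coordinates on a ball $\BB_{3\rho_0}$ about $p=0$, and we measure lengths, normals, and
curvatures in the Euclidean metric of those coordinates. For $x\in M$ with $0<|x|\le\rho_0$, let $g(x)$ be the
smaller of $|x|$ and $\inf\{|t|:t\ne0,\ x+t\nu(x)\in\overline M\}$. Let
\[
  \gamma(\rho)=\inf\{g(x)/|x|:\ \text{$x$ is $\eps$-regular and $\rho\le|x|\le\rho_0$}\}.
\]
This function is nondecreasing. It is positive, because the points in question lie in a compact subset of $M$.

Suppose that some tangent cone has multiplicity greater than one. Then by~\eqref{nearby-regular},
$\gamma(\rho)\to0$ as $\rho\to0$. Hence there are $\eps$-regular points $x_j$, with $\rho_j:=|x_j|\to0$, such that
\begin{equation}\label{almost-min}
  g_j:=g(x_j)/\rho_j\le2\gamma(\rho_j)\to0.
\end{equation}
After passing to a subsequence, $\rho_j^{-1}M\to qC$, and by~\eqref{limit-regular} the points $x_j/\rho_j$
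converge to a point $x\in C$. Since $g_j\to0$, we have $q\ge2$, and the segment of length $g_j$ normal to
$\rho_j^{-1}M$ at $x_j/\rho_j$ joins two consecutive sheets. Let $d_j>0$ be the difference of the functions
defining those sheets. The sheets tend to $C$ in ${\rm C}^1$, so a segment that joins them and is normal to one
of them has length $(1+o(1))d_j$. Thus a subsequence of $d_j/g_j$ converges to a positive Jacobi field $u$ on
$C$ with $u(x)=1$.

Let $W$ be the union of the sets $C\cap\BB(x',\eps|x'|/4)$ over all $2\eps$-regular points $x'$ of $C$.
Let $y\in W$ with $|y|>1$, and let $y_j$ be the point over $y$ on one of the two sheets.
By~\eqref{nearby-regular}, $\rho_jy_j$ is an $\eps$-regular point of $M$ for large $j$. So
by~\eqref{almost-min},
\[
  (1+o(1))\frac{d_j(y)}{|y|}\ge\frac{g(\rho_jy_j)}{|\rho_jy_j|}\ge\gamma(\rho_j)\ge\frac{g_j}2.
\]
Therefore $u(y)\ge|y|/2$, which contradicts Lemma~\ref{jacobi-lemma}. The last assertion of the theorem now
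follows from the Density Theorem.
\end{proof}

\section{Complete Hypersurfaces}\label{complete-section}

In this section, $M\subset\RR^{n+1}$ is a smooth, connected, properly embedded, stable minimal hypersurface
with $\sup_RR^{-n}|M\cap\BB_R|<\infty$. By monotonicity and by (b), every sequence $\rho_j\to\infty$ has a
subsequence for which $\rho_j^{-1}M\to qC$, where $C$ is a stable cone. We will show that $q=1$.

If $C$ has a smooth link, this follows from the theorem of Cao, Shen, and Zhu~\cite{CSZ} that $M$ has only
one end. In general, the sheets might be joined near $\sing C$ at all scales. We rule that out by a
quantitative form of the harmonic function argument of~\cite{SY} and~\cite{CSZ}.
For a function $f$ on $M\cap\BB_\rho$, let
\[
  D_f(\rho)=\rho^{2-n}\int_{M\cap\BB_\rho}|\nabla f|^2.
\]
We use the same notation on $C$ and on the dilates of $M$.

\begin{lemma}\label{cone-harmonic-lemma}
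Let $C$ be a stable cone, and let $F$ be a harmonic function on $C\cap\BB_1$ with $D_F(1)<\infty$. Then
$D_F(\theta)\to0$ as $\theta\to0$.
\end{lemma}

\begin{proof}
We first show that $F\in L^2$. Choose $\rho\in(0,1)$ so that the function $F_\rho(x)=F(\rho x)$ has finite
energy on the link $\Sigma$. By Lemma~\ref{cutoff-lemma}, the Michael--Simon inequality~\cite{MS}
\[
  \|\phi\|_{L^{2(n-1)/(n-3)}(\Sigma)}^2\le c\int_\Sigma\big(|\nabla\phi|^2+\phi^2\big)
\]
holds for bounded, locally Lipschitz functions $\phi$ of finite energy. Apply it to
$\phi=\min\{(|F_\rho|-L)^+,L'\}$. If $L$ is large, then $\{\phi>0\}$ has small area, so H\"older's inequality
allows us to absorb the term $\phi^2$. Letting $L'\to\infty$ shows that $F_\rho\in L^2(\Sigma)$. Hardy's
inequality along rays then gives $F\in L^2(C\cap\BB_1)$.

Let $\zeta$ be a smooth radial function with compact support in $\BB_1$. Test the equation $\Delta F=0$ with
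$\psi_j\zeta\max\{-L,\min\{F,L\}\}$, and let $j\to\infty$ and then $L\to\infty$. Integrating by parts along
rays, we get
\[
  \int_C|\nabla F|^2\zeta=-\int_CF\,\nabla F\cdot\nabla\zeta=\frac12\int_CF^2\Delta\zeta.
\]
Take $\zeta$ to be the superharmonic function $(|x|^2+\sigma^2)^{(2-n)/2}$ times a fixed nonnegative cutoff
that equals $1$ on $\BB_{1/2}$. Then $\Delta\zeta$ is bounded above independently of $\sigma$. Letting
$\sigma\to0$ shows that $|x|^{2-n}|\nabla F|^2$ is integrable on $C\cap\BB_{1/2}$, and the lemma follows.
\end{proof}

Let $G(\rho)$ be the set of $\eps$-regular points $x\in M$ with $\rho/4\le|x|\le\rho/2$, and let $O_f(\rho)$
be the oscillation of $f$ on $G(\rho)$.

\begin{proposition}\label{oscillation-proposition}
There is a constant $c=c(M)$ such that
\[
  O_f(R)\le c\,D_f(R)^{1/2}
\]
for all sufficiently large $R$ and all harmonic functions $f$ of finite energy on $M\cap\BB_R$.
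\end{proposition}

\begin{proof}
{\bf Step 1}: There are $\theta_0\in(0,\frac12)$ and $R_0$ with the following property. If $\rho\ge R_0$ and $f$
is harmonic with finite energy on $M\cap\BB_\rho$, then
\begin{equation}\label{decay}
  D_f(\theta\rho)\le\tfrac14D_f(\rho)\qquad\text{for some $\theta\in[\theta_0,\frac12]$}.
\end{equation}

If not, then there are dilates $M_j=\rho_j^{-1}M\to qC$ and harmonic functions $f_j$ on $M_j\cap\BB_1$ such that
$D_{f_j}(1)=1$ and $D_{f_j}(\theta)>\frac14$ for all $\theta\in[\frac1j,\frac12]$. The Bochner formula, the
Gauss equation, and the refined Kato inequality give
\[
  \tfrac12\Delta|\nabla f_j|^2\ge\frac n{n-1}\big|\nabla|\nabla f_j|\big|^2-|A|^2|\nabla f_j|^2.
\]
Combining this with stability, exactly as in the derivation of~\eqref{ssy}, we obtain
\[
  \int_{M_j}\big|\nabla|\nabla f_j|\big|^2\phi^2\le(n-1)\int_{M_j}|\nabla f_j|^2|\nabla\phi|^2
\]
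for $\phi$ with compact support in $\BB_1$. So by the Michael--Simon inequality, the functions $|\nabla f_j|$ are
uniformly bounded in $L^{2n/(n-2)}(M_j\cap\BB_{1/2})$.

Subtract from $f_j$ a constant on each sheet. After passing to a subsequence, the resulting functions converge
locally smoothly to harmonic functions $F_1,\dots,F_q$ of finite energy on $C\cap\BB_1$. By varifold
convergence, the sheets over a large compact subset of $C$ cover all of $M_j\cap\BB_{1/2}$ except a set of
small area. By the $L^{2n/(n-2)}$ bound, that set carries little energy. Therefore
\[
  \sum_{i=1}^qD_{F_i}(\theta)=\lim_jD_{f_j}(\theta)\ge\tfrac14\qquad\text{for all $\theta\in(0,\frac12)$},
\]
contrary to Lemma~\ref{cone-harmonic-lemma}.

{\bf Step 2}: After increasing $R_0$, there is a constant $c_0$ such that, for $\rho$ and $f$ as in Step~1,
\begin{equation}\label{chain}
  O_f(\rho)\le O_f(\theta\rho)+c_0D_f(\rho)^{1/2}\qquad\text{for all $\theta\in[\theta_0,\frac12]$}.
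\end{equation}

Consider arbitrary sequences $\rho_j\to\infty$, $\theta_j\in[\theta_0,\frac12]$, and $x_j\in G(\rho_j)$. After
passing to a subsequence, $\rho_j^{-1}M\to qC$ and $\theta_j\to\theta$, and by~\eqref{limit-regular},
$x_j/\rho_j\to x\in C$. Join $x$, by a path in $C\cap\BB_{3/4}$, to a $2\eps$-regular point of norm $3\theta/8$.
Lift the path to the sheet containing $x_j/\rho_j$, and connect it to that point within the sheet.
By~\eqref{nearby-regular}, the resulting path ends in $\rho_j^{-1}G(\theta_j\rho_j)$ for large $j$. These paths
have bounded length, and they have neighborhoods in $\rho_j^{-1}M$ that converge smoothly. By the interior
gradient estimate, the values of a harmonic function $f$ at the two ends of the corresponding path in $M$
differ by at most $c\,D_f(\rho_j)^{1/2}$, with $c$ independent of $j$ and $f$.

Since the sequences were arbitrary, there is a $c_0$ such that, for large $\rho$, each value of $f$ on $G(\rho)$
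is within $\frac12c_0D_f(\rho)^{1/2}$ of a value of $f$ on $G(\theta\rho)$. This proves~\eqref{chain}.

{\bf Step 3}: Let $f$ be as in the proposition. Iterating~\eqref{decay} gives radii $R=r_0>r_1>\dots>r_N$,
where $r_N$ is the first one less than $R_0$, such that $\theta_0\le r_{i+1}/r_i\le\frac12$ and
$D_f(r_i)\le4^{-i}D_f(R)$. In particular,
\begin{equation}\label{all-scales}
  D_f(r)\le\theta_0^{2-n}D_f(R)\qquad\text{for $R_0\le r\le R$}.
\end{equation}
Summing~\eqref{chain} gives $O_f(R)\le O_f(r_N)+2c_0D_f(R)^{1/2}$.

Since $M$ is connected and proper, $M\cap\overline\BB_{R_0}$ lies in a compact connected subset of
$M\cap\BB_{R_1}$ for some $R_1>R_0$. If $R\ge R_1$, then the interior gradient estimate on that fixed set gives
$O_f(r_N)\le c_1D_f(R_1)^{1/2}$, where $c_1=c_1(M)$. Together with~\eqref{all-scales}, this proves the proposition.
\end{proof}

\begin{theorem}\label{complete-theorem}
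Every tangent cone to $M$ at infinity has multiplicity one, and
\[
  |M\cap\BB(x,R)|\le180\,n^{3/2}\,\omega_nR^n\qquad\text{for all $x$ and $R$}.
\]
\end{theorem}

\begin{proof}
Suppose that $M_j=R_j^{-1}M\to qC$, where $R_j\to\infty$ and $q\ge2$. Fix a $2\eps$-regular point $x'\in C$ with
$|x'|=3/8$, and fix a small neighborhood $V$ of $x'$ in $C$. Let $\delta>0$. By Lemma~\ref{cutoff-lemma}, there
is a Lipschitz function $\psi$ with compact support in $C$ such that $\psi=1$ on $V$ and
$\int_{C\cap\BB_2}|\nabla\psi|^2<\delta$.

Define $\phi_j$ on $M_j$ by lifting $\psi$ to the top sheet and extending by zero. Let $f_j$ minimize the energy
among functions with $f_j-\phi_j\in W^{1,2}_0(M_j\cap\BB_1)$. Then $f_j$ is harmonic, and for large $j$,
\[
  D_{f_j}(1)+D_{f_j-\phi_j}(1)=D_{\phi_j}(1)\le\delta.
\]
For $\chi\in W^{1,2}_0(M_j\cap\BB_1)$, minimality gives $n\int\chi^2=-2\int\chi\,x\cdot\nabla\chi$, and so
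$\int\chi^2\le\int|\nabla\chi|^2$. Hence $\int_{M_j\cap\BB_1}(f_j-\phi_j)^2\le\delta$.

Over $V$, the function $\phi_j$ is $1$ on the top sheet and $0$ on the bottom sheet. By interior estimates for
harmonic functions, $|f_j-\phi_j|\le c'\sqrt\delta$ at the points of those two sheets over $x'$, where $c'$ does
not depend on $\delta$. Both points lie in $R_j^{-1}G(R_j)$ for large $j$, by~\eqref{nearby-regular}. Thus
Proposition~\ref{oscillation-proposition} gives
\[
  1-2c'\sqrt\delta\le c\sqrt\delta,
\]
which is false for small $\delta$.

Therefore $q=1$. By the monotonicity formula, every area ratio of $M$ is at most $\Theta(C)$, and the Density
Theorem completes the proof.
\end{proof}

\section{Appendix: Cutoff Functions}

We record the standard construction used above to integrate by parts across singular sets.

\begin{lemma}\label{cutoff-lemma}
Let $N$ be a minimal cone or the link of one. Let $d=\dim N$ and $S=\overline N\setminus N$, and suppose that
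$\HH^{d-p}(S)=0$, where $1\le p\le d$. Given $R>1$, there are Lipschitz functions $\psi_j:\RR^{n+1}\to[0,1]$,
each vanishing near $S\cap\overline\BB_R$, such that
\[
  \int_N|\nabla\psi_j|^p\to0
\]
and such that $\psi_j=1$ on any given compact subset of $N$ for large $j$.
\end{lemma}

\begin{proof}
If $S$ is empty, let $\psi_j=1$. Otherwise, cover $S\cap\overline\BB_R$ by finitely many balls $\BB(x_i,r_i)$
centered on that set, with $r_i<1/j$ and $\sum r_i^{d-p}<1/j$. For each $i$, take a function with values in
$[0,1]$ that is $0$ on $\BB(x_i,r_i)$, is $1$ outside $\BB(x_i,2r_i)$, and has Lipschitz constant $1/r_i$.
Let $\psi_j$ be the minimum of these functions. By the monotonicity formula,
$|N\cap\BB(x_i,2r_i)|\le c\,r_i^d$, where $c$ depends only on $N$. Hence
$\int_N|\nabla\psi_j|^p\le c\sum r_i^{d-p}<c/j$.
\end{proof}

\end{document}
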